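# Reductions of 2-dimensional semi-stable representations of large weight over unramified fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K/\mathbb Q_p$ be unramified of degree $f$. We give a closed formula for the mod $p$ reductions of 2-dimensional crystalline and semi-stable representations of $G_K$ whose slopes or $\mathcal L$-invariants lie in the analog for $K$ of Gouvêa's range. The Hodge–Tate weights are unbounded. As they grow, the formula covers a proportion $1-O(f/p)$ of that range. For weights up to an exponential function of $p$, it holds under an explicit genericity condition on the slopes.

## 1. Introduction

Fix a prime $p$ and let $K$ be the unramified extension of $\mathbb Q_p$ of degree $f$. We compute the semi-simple mod $p$ reduction $\overline V$ for a large class of 2-dimensional semi-stable representations $V$ of $G_K$, crystalline or not, with no bound on the weights or slopes. Representations of this kind occur at $p$ in the Galois representations attached to Hilbert modular forms.

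### 1.1. Main results

Let $F/\mathbb Q_p$ be a sufficiently large finite extension, with valuation $v$ such that $v(p)=1$. Index the embeddings $\tau_i:K\to F$ by $i\in\mathbb Z/f$, so that $\tau_i\circ\varphi=\tau_{i-1}$. A filtered $(\varphi,N)$-module then decomposes as $D=\bigoplus D_i$, with $\varphi:D_{i-1}\to D_i$. We take $D_i=Fe_1\oplus Fe_2$, with filtration jumps $0<h_i$, and consider two families:

$$
\begin{array}{llll}
\text{(cr)}& \varphi=\operatorname{diag}(\alpha_i,\beta_i),& N=0,& \operatorname{Fil}^{h_i}D_i=F(e_1+e_2);\\[2pt]
\text{(st)}& \varphi=\operatorname{diag}(p\vartheta_i,\vartheta_i),& Ne_1=e_2,\ Ne_2=0,& \operatorname{Fil}^{h_i}D_i=F(e_1+\mathcal L_ie_2).
\end{array}
$$

In case (st) we assume that $\mathcal L_i^*=p\mathcal L_i-\mathcal L_{i-1}$ is non-zero, and we define $\alpha_i=p\vartheta_i/\mathcal L_i^*$ and $\beta_i=\vartheta_i\mathcal L_i^*$.

In both cases we assume $D$ is weakly admissible and write $D=D_{\rm st}^*(V)$. Put $t_i=v(\alpha_i/\beta_i)$. We are interested in those $t=(t_i)$ that lie in the polytope $\Omega\subseteq\mathbb R^f$ defined by

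$$
\begin{array}{ll}
\text{(cr)}& |pt_i-t_{i+1}|<(p-1)h_i<pt_i+t_{i+1}\quad\text{for all }i;\\[2pt]
\text{(st)}& 0<t_i\ \text{ and }\ pt_i+t_{i+1}<(p-1)h_i\quad\text{for all }i.
\end{array}
$$

For $f=1$, the first condition is Gouvêa's range $0<v(a_p)<h/(p+1)$. The second reads $\frac12-\frac{(p-1)h}{2(p+1)}<v(\mathcal L)<\frac12$.

Over $\mathbb Q_p$, Breuil–Mézard [BM] and Chitrao–Ghate [CG1] treated case (st) in small weights, the latter for all $h\le p$. Bergdall, Levin, and Liu [BLL] allowed any weight and proved that $\overline V$ is constant once $v(\mathcal L)$ is very negative (see also [CG2]). In case (cr), there are results for large slopes ([BLZ], [BL]) and for small slopes ([BGR], [BGV]). The ghost theorem of Liu, Truong, Xiao, and Zhao [LTXZ] gives the slopes of the crystalline lifts of a very generic reducible representation.

Much less is known for $f>1$. Dousmanis [Dou] and Guzman [Guz] treat crystalline representations of any weight near special points, where the reduction is constant. Han and Park [HP] study case (st) in weights less than $p$. An algorithm of Caruso and Lubicz [CL] applies to any single $V$. We know of no earlier formula for $f>1$ that describes how $\overline V$ varies across $\Omega$ in large weight.

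Our formula depends on auxiliary integers. A *center* is a collection of integers $(b_i,c_i)_{i\in\mathbb Z/f}$ such that, with $d_i=h_i+c_i-b_i$,

$$0<b_i<c_i<d_i\ \text{ in case (cr)},\qquad 0<c_i<b_i<d_i\ \text{ in case (st)}.$$

We set

$$\delta_i=d_i-b_i,\qquad k_i=\delta_i-pc_{i-1},\qquad n_i=b_i-c_i+pc_{i-1},\qquad \Lambda=\lfloor\log_p\max_i d_i\rfloor .$$

Given an integer $\ell\ge0$, the center is *$\ell$-regular* if the following hold for every $i$.

- **(R1)** $30(\ell+1)\le k_i\le p-30(\ell+1)$.
- **(R2)** Each of $b_i,\ d_i,\ c_i-b_i,\ d_i-c_i$ has valuation at most $\ell$, and $v(c_i+j)\le \ell+|j|$ for all integers $j\neq-c_i$.
- **(R3)** In case (st), $\Lambda\le\ell+c_i$.

Let $\binom cb^*$ be $c(c-1)\cdots(c-b+1)/b!$ with the zero factor, if there is one, omitted. Define

$$\kappa_i=\binom{d_i}{b_i}\Big/\binom{c_i}{b_i}^{\!*},\qquad 
\Delta_i=(-1)^{b_i+1}\,\frac{\delta_i\binom{c_i}{b_i}^*}{(d_i-c_i)\binom{d_i}{c_i}},\qquad
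\psi_i=\frac{p\,d_i(c_i-b_i)}{\delta_i(\delta_i-1)},$$

$$\mu_i=\frac{\beta_i\kappa_i}{p^{b_i}},\qquad 
\nu_i=\frac{\alpha_i\beta_i}{p^{h_i}}\,(-p)^{c_{i-1}-c_i}\,\frac{\Delta_{i-1}}{\Delta_i}.$$

Put $r_i^-=-1-v(b_i(d_i-c_i))$ and $r_i^+=1+v(d_i(c_i-b_i))$. We consider the cyclic system

$$r_i+|r_{i-1}|=v(\mu_i^2/\nu_i),\qquad r_i^-<r_i\le r_i^+ .\tag{1.1}$$

It depends on $V$ only through the weights and $t$, because

$$v(\mu_i^2/\nu_i)=\delta_i-c_{i-1}-t_i+v(\kappa_i^2\Delta_i/\Delta_{i-1}).\tag{1.2}$$

A solution of (1.1) defines maps $g_i:\{1,2\}\to\{1,2\}$, and attaches an exponent and a constant to each step $j\mapsto g_i(j)$:

| condition on $j$ | $g_i(j)$ | exponent | constant |
|---|---|---|---|
| $(-1)^jr_{i-1}\le0$ | $2$ | $n_i$ | $\mu_i$ |
| $(-1)^jr_{i-1}>0$ and $r_i<r_i^+$ | $1$ | $n_i+k_i$ | $(-1)^{j+1}\nu_i/\mu_i$ |
| $(-1)^jr_{i-1}>0$ and $r_i=r_i^+$ | $2$ | $n_i+k_i-1$ | $(-1)^{j}\psi_i\nu_i/\mu_i$ |

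If $g_f\circ\cdots\circ g_1$ has a fixed point, call it $j_0$ and put $f'=f$. Otherwise put $j_0=1$ and $f'=2f$. Let $j_i=g_i(j_{i-1})$, and let $m_i$ and $a_i$ be the exponent and constant of the $i$-th step.

Write $\operatorname{unr}(a)$ for the unramified character taking an arithmetic Frobenius to $\bar a$. Write $\omega_{f'}$ for the fundamental character of $G_{\mathbb Q_{p^{f'}}}$ defined by $(-p)^{1/(p^{f'}-1)}$ and an embedding extending $\tau_0$.

**Theorem 1.1.** *Suppose that (1.1) has a rational solution for some $\ell$-regular center. Then $a_1\cdots a_{f'}$ is a unit. Put*

$$\chi=\operatorname{unr}(a_1\cdots a_{f'})\cdot\omega_{f'}^{\,\sum_{i=1}^{f'}p^{f'-i}m_i}.$$

*If $f'=f$, then $\overline V\cong\chi\oplus\chi^{-1}\det\overline V$. If $f'=2f$, then $\overline V$ is irreducible and is induced from $\chi$.*

The second theorem shows that this hypothesis usually holds. Let $H=\max_i h_i$.

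**Theorem 1.2.**

*(a) Let $\ell\ge1$ and $H\le p^\ell$. Suppose that $t\in\Omega$, that the two sides of each inequality defining $\Omega$ differ by at least $5p(\ell+1)$, and that*

$$\text{every } t_i \text{ is at distance at least } 35(\ell+1) \text{ from } (p-1)\mathbb Z.$$

*Then Theorem 1.1 applies to $V$, with a center satisfying $c_{i-1}=\lfloor t_i/(p-1)\rfloor$ and $|\delta_i-c_{i-1}-t_i|\le5\ell+3$.*

*(b) There is an absolute constant $C_0$ with the following property. Fix $p$ and $f$. For all weights there is a finite union of boxes $\Omega'\subseteq\Omega$ such that Theorem 1.1 applies to every $V$ with $t\in\Omega'$, and*

$$\operatorname{vol}\Omega'\ge(1-C_0f/p)\operatorname{vol}\Omega-o(H^f)\qquad\text{as }H\to\infty .$$

The error term in (b) is negligible in parallel weight, for instance, where $\operatorname{vol}\Omega$ is a positive constant times $H^f$.

Breuil, Buzzard, and Emerton conjectured that a crystalline representation of $G_{\mathbb Q_p}$ of even weight with reducible reduction has integral slope (see [BG]). We obtain the following analog for $K$.

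**Corollary 1.3.** *Under the hypothesis of Theorem 1.1, if $\overline V$ is reducible then $\sum_i\pm\frac{h_i-t_i}2\in\mathbb Z$ for some choice of signs.*

**Example 1.4.** Let $f=1$ and $\alpha\beta=p^h$. Then $\nu=1$, and the equation in (1.1) is $r+|r|=2v(\mu)$. Thus

$$\overline V\cong\begin{cases}\operatorname{unr}(\mu)\,\omega_1^{b}\oplus\operatorname{unr}(\mu^{-1})\,\omega_1^{h-b}&\text{if }v(\mu)=0,\\[2pt]
\operatorname{Ind}\big(\operatorname{unr}(-1)\,\omega_2^{h+(p-1)(b-c)}\big)&\text{if }0<v(\mu)<r^+.\end{cases}$$

In case (cr) with $b=1$, we get $\mu=\frac{\beta}{p}\cdot\frac{h+c-1}{c}$, which reduces to the generic constant in [BGR, Theorem 1.1]. In case (st), formally setting $c=0$ gives

$$\mu=(1-p)(-1)^b\,b\binom{h-b}{b}p^{(h-1)/2-b}\mathcal L.$$

For $v(\mathcal L)<0$ this reduces to the constant in [CG1, Theorem 1.1]. These comparisons are only checks and are not used below.

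**Remark 1.5.** We do not determine $\overline V$ for every $V$. Condition (R1) forces $p\ge61$, though we have not optimized the constants. We do not treat centers with some $k_i$ close to $0$ or $p$, where [BGR] and [CG1] show that the answer can take a different form. Nor do we treat the regions of very large slope or $\mathcal L$-invariant, which are the subject of [BLZ], [BLL], and [Guz].

### 1.2. Overview of strategy

As in [BL] and [BLL], we begin with Kisin's $\varphi$-module $\mathcal M$ on the open unit disc and look for a basis in which Frobenius is integral. Near the origin, $\mathcal M_i$ consists of pairs $(P,Q)$ such that $P+Q$, or $P+Q\log x$, vanishes to order $h_i$ at $x=1$. This is a Padé problem, and a center prescribes which monomials may occur in $P$ and $Q$.

In the resulting basis, Frobenius is close to $\operatorname{diag}(u^{n_i+k_i},u^{n_i})$ times a constant matrix. So the large weight $h_i$ is replaced by $k_i<p$. The system (1.1) says that the basis can be rescaled to make this approximation integral, up to a removable unipotent factor. A contraction argument then removes the error.

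The residue formula we use for Padé approximants goes back to Hermite and Mahler [Mah]. Yamashita and Yasuda have used hypergeometric polynomials and Padé approximation to construct Wach modules over $\mathbb Q_p$ (see [Yas]). Our contraction argument is a variant of those in [Ked, Section 6.1] and [BL, Section 4].

### 1.3. Global context

For $f=1$, the polytope $\Omega$ is asymptotically where the parameters of eigenforms are expected to equidistribute. This is a conjecture of Gouvêa [Gou] in case (cr) and of Bergdall–Pollack [BP] in case (st). Cases of the two conjectures are proved in [LTXZ] and [An]. This is why we expect $\Omega$ to be the relevant region for Hilbert modular forms. Our results are purely local, and we prove nothing about the distribution of eigenforms in $\Omega$.

## 2. Theoretical background

### 2.1. Notations

Let $\mathcal O_F$, $\mathfrak m_F$, and $\mathbb F$ be the ring of integers, maximal ideal, and residue field of $F$. Frobenius acts $F$-linearly on Laurent series by $\varphi(u)=u^p$. We use the uniformizer $-p$ and put $x=-u/p$.

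For $s>0$ let $v_s(\sum a_nu^n)=\inf_n(v(a_n)+ns)$, so that $v_s\circ\varphi=v_{ps}$. The valuation of a matrix is the least valuation of its entries. We write

$$\mathsf U(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad \mathsf L(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad [y]_m=y(y-1)\cdots(y-m+1).$$

Let $\mathcal R$ be the Robba ring over $F$. Let $\mathcal R_s^{\rm int}$ be the ring of Laurent series with coefficients in $\mathcal O_F$ that converge on $0<v(u)\le s$, and let $\mathcal R^{\rm int}=\bigcup_s\mathcal R_s^{\rm int}$.

### 2.2. Kisin modules

We follow the conventions of [Kis], with $\log p=0$ and $N(\log u)=1$. Kisin attaches to $D$ a vector bundle $\mathcal M=\bigoplus\mathcal M_i$ on the open unit disc. It comes with maps $\varphi^*\mathcal M_{i-1}\to\mathcal M_i$ that are isomorphisms away from $u=-p$.

Let $\mathcal A$ be the ring of analytic functions on the disc $v(u)>1/p$. By the definition in [Kis, Section 1.2], the sections of $\mathcal M_i$ on this disc are the elements of

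$$\big(\mathcal A[\tfrac1{1-x},\log u]\otimes_F D_i\big)^{N=0}$$

whose expansion at $x=1$, with $\log u\mapsto\log x$, lies in

$$F[\![1-x]\!]\otimes D_i+(1-x)^{-h_i}F[\![1-x]\!]\otimes\operatorname{Fil}^{h_i}D_i .$$

Define a basis $(\tilde e_1,\tilde e_2)$ of the kernel of $N$ to be $(e_1,-e_2)$ in case (cr), and $(e_2,\ (\log u-\mathcal L_i)e_2-e_1)$ in case (st). The sections of $\mathcal M_i$ are then the elements $(1-x)^{-h_i}(P\tilde e_1+Q\tilde e_2)$, with $P,Q\in\mathcal A$, such that

$$P+Q\equiv0\ \ \text{(cr)},\qquad P+Q\log x\equiv0\ \ \text{(st)}\qquad \bmod (1-x)^{h_i}.\tag{2.1}$$

In these bases Frobenius has matrix

$$\Phi_i=\begin{pmatrix}\alpha_i&0\\0&\beta_i\end{pmatrix}\ \text{ (cr)},\qquad \Phi_i=\vartheta_i\begin{pmatrix}1&\mathcal L_i^*\\0&p\end{pmatrix}\ \text{ (st)}.\tag{2.2}$$

Let $G_\infty$ be the absolute Galois group of the Kummer tower $K((-p)^{1/p^\infty})$. It surjects onto the tame quotient of $G_K$, so $\overline V$ is determined by $\overline V|_{G_\infty}$. We use Fontaine's contravariant equivalence between étale $\varphi$-modules and representations of $G_\infty$.

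**Proposition 2.1.** *Suppose the $\mathcal M_i\otimes\mathcal R$ have bases in which Frobenius has matrices $A_i\in\mathrm{GL}_2(\mathcal R^{\rm int})$. Then the $\varphi$-module over $\mathbb F(\!(u)\!)$ with matrices $\overline A_i$ corresponds to a representation with semi-simplification $\overline V|_{G_\infty}$.*

*Proof.* By [Kis, Theorem 1.3.8, Lemma 1.3.13, Proposition 2.1.5], $\mathcal M$ descends to a Kisin module whose associated representation is a lattice in $V|_{G_\infty}$. This Kisin module and the given bases each span an étale $\varphi$-module over $\mathcal R^{\rm int}[1/p]$ inside $\mathcal M\otimes\mathcal R$.

Base change to $\mathcal R$ is fully faithful on such modules [Ked, Theorem 6.3.3], so the two coincide. Hence the $p$-adic completion of the $\mathcal R^{\rm int}$-span of the given bases corresponds to a $G_\infty$-stable $\mathcal O_F$-lattice in $V$. The Brauer–Nesbitt theorem finishes the proof. ∎

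The next lemma reads off a character from leading terms. Let $\varepsilon_1,\varepsilon_2$ be the standard column vectors.

**Lemma 2.2.** *Consider an étale $\varphi$-module with matrices $\overline A_i\in u^{n_i}\mathrm{Mat}_2(\mathbb F[\![u]\!])$, for $i\in\mathbb Z/f'$. Suppose that*

$$\overline A_i\varepsilon_{j_{i-1}}\in \bar a_iu^{m_i}\big(\varepsilon_{j_i}+u\,\mathbb F[\![u]\!]^2\big)$$

*with $\bar a_i\in\mathbb F^\times$ and $m_i-n_i\le p-2$. Then the associated representation has the quotient $\operatorname{unr}(\prod\bar a_i)\,\omega_{f'}^m$, where $m=\sum_{i=1}^{f'} p^{f'-i}m_i$.*

*Proof.* The map $y\mapsto\bar a_i^{-1}u^{-m_i}\overline A_i\varphi(y)$ sends $u^e\mathbb F[\![u]\!]^2$ into $u^{e+1}\mathbb F[\![u]\!]^2$ for every $e\ge1$. So it is a contraction from $\varepsilon_{j_{i-1}}+u\mathbb F[\![u]\!]^2$ to $\varepsilon_{j_i}+u\mathbb F[\![u]\!]^2$.

The composite of these $f'$ maps therefore has a fixed point $y$. It generates a rank one submodule with $\varphi^{f'}(y)=(\prod\bar a_i)u^my$. The character of this module is the stated one, as one sees by adjoining $u^{1/(p^{f'}-1)}$. ∎

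### 2.3. Products of consecutive integers

**Lemma 2.3.** *A product of $m\ge1$ consecutive non-zero integers, each of valuation at most $E$, has valuation between $v(m!)$ and $v((m-1)!)+E$.*

*Proof.* The lower bound is the integrality of binomial coefficients. Let $y_0$ be a factor of largest valuation. Every other factor $y$ satisfies $v(y)\le v(y-y_0)$. The product of these differences is $\pm j!\,(m-1-j)!$ for some $j$, and this divides $(m-1)!$. ∎

In particular, for $0\le j<n$, both $\binom nj$ and $(n-j)\binom nj$ have valuation at most $\lfloor\log_pn\rfloor$.

## 3. An explicit basis

In this section we fix a center and scalars $\zeta_i,\rho_i\in F^\times$. We usually drop the index $i$. In Sections 3 and 4, a prime on an indexed quantity refers to the index $i-1$.

### 3.1. Padé approximants

Consider the polynomial of degree $h+2$

$$\Pi(z)=\prod_{j=0}^b(z-j)\prod_{j=c}^d(z-j).$$

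Its roots are simple, except that $c,\dots,b$ are double roots in case (st). For each root $j$, let $\gamma_j$ be the leading Laurent coefficient of $1/\Pi$ at $j$. The identity $z(z-c)\Pi(z-1)=(z-b-1)(z-d-1)\Pi(z)$ gives

$$\frac{\gamma_{j-1}}{\gamma_j}=\frac{j(j-c)}{(j-b-1)(j-d-1)}\tag{3.1}$$

whenever none of the four factors vanishes. Directly from the definition,

$$\gamma_0^{-1}=(-1)^{h+1}\frac{b!\,d!}{(c-1)!},\qquad
\gamma_c^{-1}=(-1)^{d-c}\,b!\binom cb^{\!*}(c-b)\,(d-c)!,\qquad
\gamma_d^{-1}=[d]_b\,\delta\,(d-c)!.$$

Since $d-c=h-b$, it follows that

$$\frac{\gamma_c}{\gamma_d}\cdot\frac{c-b}{\delta}=(-1)^{h-b}\kappa,\qquad
\frac{\gamma_0}{\gamma_c}\cdot\frac{c\,\delta}{(d-c)(c-b)}=\Delta.\tag{3.2}$$

**Lemma 3.1.** *The ratio of any two of the $\gamma_j$ has valuation in $[-4\Lambda,4\Lambda]$. If $p\nmid\delta$, then $v(\Delta)\in[-2\Lambda,\Lambda]$ and $v(\kappa^2\Delta)\in[-2\Lambda,3\Lambda]$.*

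*Proof.* The number $\gamma_j^{-1}$ is a product of two runs of consecutive integers, of lengths $b+1$ and $d-c+1$, with zero omitted. By Lemma 2.3 and the sentence after it, the two runs have valuations within $\Lambda$ of $v(b!)$ and $v((d-c)!)$, respectively. This proves the first claim.

Next, $\binom db$ and $(d-c)\binom dc$ have valuation in $[0,\Lambda]$. The number $\binom cb^*$ equals $\binom cb$ in case (cr) and $\pm1/\big((b-c)\binom bc\big)$ in case (st), so its valuation lies in $[-\Lambda,\Lambda]$. The other claims follow. ∎

For $q\in F[z]$ of degree at most 1, consider

$$R_q=\sum_j\operatorname*{Res}_{z=j}\frac{q(z)\,x^z}{\Pi(z)}\in F[\![1-x]\!].$$

The coefficient of $(x-1)^m$ in $R_q$ is the sum of the residues of $q(z)\binom zm/\Pi(z)$. For $m<h$ this rational function has degree at most $-2$, so the sum is zero. Thus $(1-x)^h$ divides $R_q$.

A simple root $j$ contributes $\gamma_jq(j)x^j$ to $R_q$. A double root contributes

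$$\gamma_jq(j)\,x^j\log x+\gamma_j\Big(\frac{dq}{dz}-q(j)\sum_{e\ne j}\frac1{j-e}\Big)x^j,\tag{3.3}$$

where $e$ runs over the other roots, with multiplicity.

In case (cr), write $R_q=P_q+Q_q$, where $P_q$ has exponents in $[0,b]$ and $Q_q$ has exponents in $[c,d]$. In case (st), write $R_q=P_q+Q_q\log x$, where $P_q$ has exponents in $[0,d]$ and $Q_q$ has exponents in $[c,b]$. In both cases $(P_q,Q_q)$ satisfies (2.1).

Let $W$ be the matrix whose columns are the pairs $(P_q,Q_q)$ for

$$q_1=\zeta\,\frac{(-p)^c}{\gamma_c}\cdot\frac{z-d}{c-d},\qquad q_2=\zeta\rho\,\frac{(-p)^c}{\gamma_c}\cdot\frac{z-b}{c-b}.$$

Let $w$ be the identity matrix in case (cr) and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in case (st). Extracting the lowest and the highest terms of $W$ gives

$$W=\operatorname{diag}(\gamma_0,\gamma_cx^c)\,\Psi^0\,C,\qquad wW=\operatorname{diag}(S_1x^b,S_2x^d)\,\Psi.\tag{3.4}$$

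Here $\Psi^0\in1+x\mathrm{Mat}_2(F[x])$ and $\Psi\in1+x^{-1}\mathrm{Mat}_2(F[x^{-1}])$. The constants are $S_1=\gamma_bq_1(b)$, $S_2=\gamma_dq_2(d)$, and

$$C=\begin{pmatrix}q_1(0)&q_2(0)\\q_1(c)&q_2(c)\end{pmatrix}
=\frac{\zeta(-p)^c}{\gamma_c}\begin{pmatrix}\frac d{d-c}&\frac{-\rho b}{c-b}\\[2pt]1&\rho\end{pmatrix}.\tag{3.5}$$

The last matrix in (3.5) has determinant $\rho c\delta/((d-c)(c-b))$.

**Proposition 3.2.** *We have*

$$\det\Psi^0=(1-x)^h,\qquad \det\Psi=(1-x^{-1})^h,\qquad \det W=\zeta^2\rho\,\Delta\,(-p)^cu^c(1-x)^h.$$

*The columns of $(1-x)^{-h}W$ form a basis of $\mathcal M_i$ on the punctured disc $1/p<v(u)<\infty$.*

*Proof.* The polynomial $\det W$ is divisible by $x^c$, and by $(1-x)^h$ because of (2.1). Its degree is at most $b+d=c+h$. So it is a constant multiple of $x^c(1-x)^h$, and the three formulas follow from (3.4) and (3.2).

Condition (2.1) has colength $h$ at $x=1$ and imposes nothing elsewhere. This gives the last assertion. ∎

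### 3.2. The matrix of Frobenius

Put $\Theta=(1-x^{-1})^h\Psi^{-1}$, which is the adjugate of $\Psi$. Put $\Xi=\varphi\big((1-x)^{-h_{i-1}}\Psi^0_{i-1}\big)$.

**Theorem 3.3.** *In the bases of Proposition 3.2, the matrix of $\varphi:\mathcal M_{i-1}\to\mathcal M_i$ is*

$$A=\Theta\;\mathsf U(y_1)\;Y\;\mathsf L(y_2)\;\Xi\;C',\qquad Y=\operatorname{diag}(\lambda_1u^{n+k},\lambda_2u^n),$$

*with $\lambda_1,\lambda_2\in F^\times$. The matrix $T=\operatorname{diag}(\lambda_1,\lambda_2)\,C'$ satisfies*

$$(T_{21},T_{22})=\frac{\zeta'\mu}{\zeta\rho}\,(1,\rho'),\qquad \det T=\frac{\zeta'^2\rho'}{\zeta^2\rho}\,\nu.\tag{3.6}$$

*In case (cr), $y_1=y_2=0$. In case (st),*

$$y_1=\frac{p}{\mathcal L^*}\frac{S_2}{S_1}x^{\delta},\qquad y_2\in F^\times u^{-pc'},\qquad y_1y_2=-\frac{\lambda_1}{\lambda_2}u^k.\tag{3.7}$$

*Proof.* The matrix in question is

$$A=(1-x)^h(wW)^{-1}\cdot w\Phi\cdot\varphi\big((1-x)^{-h'}W'\big).\tag{3.8}$$

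In case (cr), $w\Phi=\operatorname{diag}(\alpha,\beta)$. In case (st), (2.2) gives

$$w\Phi=\vartheta\begin{pmatrix}0&p\\1&\mathcal L^*\end{pmatrix}=\mathsf U(p/\mathcal L^*)\operatorname{diag}(-\alpha,\beta)\,\mathsf L(1/\mathcal L^*).$$

Substitute (3.4) into (3.8), use $(1-x)^h\Psi^{-1}=(-x)^h\Theta$, and move the diagonal factors to the middle. This gives the factorization, with

$$Y=(-x)^h\operatorname{diag}(S_1x^b,S_2x^d)^{-1}\operatorname{diag}(\pm\alpha,\beta)\operatorname{diag}\big(\gamma'_0,\gamma'_{c'}\varphi(x)^{c'}\big).$$

The exponents of $u$ in $Y$ are $h-b=n+k$ and $h-d+pc'=n$. The same step gives the first two claims in (3.7). The third holds because the upper left entry of $\mathsf U(y_1)Y\mathsf L(y_2)$ vanishes, as that of $w\Phi$ does.

By (3.2), $S_2=(-1)^{h-b}\zeta\rho(-p)^c/\kappa$. Also $x^{h-d}=(-p)^{c-b}u^{b-c}$, and the second row of $\operatorname{diag}(\gamma_0',\gamma'_{c'}\varphi(x)^{c'})C'$ is $\zeta'u^{pc'}(1,\rho')$. Hence the second row of $YC'$ is

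$$\frac{\beta\kappa}{p^b}\cdot\frac{\zeta'}{\zeta\rho}\,u^n\,(1,\rho'),$$

which is the first formula in (3.6). For the second, take determinants in (3.8), using Proposition 3.2, $\det\Phi=\alpha\beta$, and $(1-x)^h=(u/p)^h\det\Theta$. ∎

## 4. Descent and reductions

We now assume the hypothesis of Theorem 1.1. By (R1) and (R2),

$$p\ge60(\ell+1),\qquad p\nmid\delta,\qquad |r|\le2\ell+1 .$$

Weak admissibility gives $\sum v(\alpha_i\beta_i)=\sum h_i$, so $\sum v(\nu_i)=0$. After enlarging $F$, we may therefore choose $\rho_i$ and $\zeta_i$ such that

$$v(\rho)=r,\qquad 2v(\zeta'/\zeta)+r'-r+v(\nu)=0 .$$

Then (3.6) and (1.1) give

$$v(\det T)=0,\qquad \min\big(v(T_{21}),v(T_{22})\big)=\tfrac12\big(v(\mu^2/\nu)-r-|r'|\big)=0.\tag{4.1}$$

Comparing with (3.5), we find

$$\theta:=v(\lambda_1/\lambda_2)=v\big((d'-c')(c'-b')\big)-v(c')-|r'|,\qquad\text{so }|\theta|\le3\ell+1.\tag{4.2}$$

Choose $j^*\in\{1,2\}$ such that $T_{2j^*}$ is a unit. Put $\eta=T_{1j^*}/T_{2j^*}$ and $T^0=\mathsf U(-\eta)T$. By (4.1), $T^0\in\mathrm{GL}_2(\mathcal O_F)$. By (3.5) and (4.2), $v(\eta)\ge-4\ell-1$. Our approximation to Frobenius is

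$$B=\Theta\,\operatorname{diag}(u^{n+k},u^n)\,T^0.\tag{4.3}$$

### 4.1. Preparing for descent

**Lemma 4.1.**

*(a) For $0<s\le2/3$ we have $\Theta\in\mathrm{GL}_2(\mathcal R_s^{\rm int})$ and $v_s(\Theta^{\pm1})\ge-s$. Moreover $\Theta\equiv\mathsf L(-\psi\rho^{-1}u^{-1})\bmod\mathfrak m_F$, and $v(\psi/\rho)=r^+-r$.*

*(b) The coefficient of $x^m$ in $\Psi^0$ has valuation at least $-6\ell-5m$.*

*Proof.* (a) For $m\ge1$, let $E_m$ be the largest valuation of a non-zero integer $\delta+j$ with $|j|\le m$. We first check that

$$E_m\le(m-1)/3.\tag{4.4}$$

If $m<30(\ell+1)$, then $E_m=0$ by (R1). In general, if $p$ divides $\delta+j$, then $\delta+j=p(c'+e)$ with $|e|\le1+m/p$. So (R2) gives $E_m\le\ell+2+m/p$. For $m\ge30(\ell+1)$ this is at most $m/12$, which proves (4.4).

Write $\Psi=G^{-1}\Psi^1G$, where $G=\operatorname{diag}(G_1,G_2)=\operatorname{diag}(q_1(b),q_2(d))$. Then $\Psi^1$ is the matrix defined like $\Psi$, but from the polynomials $(d-z)/\delta$ and $(z-b)/\delta$. We have $G_2/G_1=\rho(d-c)/(c-b)$, so the bounds on $r$ in (1.1) give $|v(G_2/G_1)|\le2\ell+1$.

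Leave aside the terms of the second row of $\Psi^1$ with $m\ge\delta$, which occur only in case (st). The other non-zero coefficients of $x^{-m}$ in the two rows are

$$\frac{\gamma_{b-m}}{\gamma_b}\cdot\frac{(\delta+m,\,-m)}{\delta},\qquad \frac{\gamma_{d-m}}{\gamma_d}\cdot\frac{(m,\,\delta-m)}{\delta}.$$

By (3.1),

$$\frac{\gamma_{b-m}}{\gamma_b}=\frac{[b]_m[b-c]_m}{m!\,(\delta+1)\cdots(\delta+m)},\qquad
\frac{\gamma_{d-m}}{\gamma_d}=\frac{(-1)^m[d]_m[d-c]_m}{m!\,(\delta-1)\cdots(\delta-m)}.$$

Lemma 2.3 shows that both ratios have valuation at least $-E_m$. Multiplying by $m$ replaces $m!$ by $(m-1)!$, and we may then split off the first factor of each falling factorial. So the off-diagonal coefficients have valuations at least $v(b(b-c))-E_m$ and $v(d(d-c))-E_m$.

After conjugating by $G$, the valuations of the coefficient of $x^{-m}$ in $\Psi$ are bounded below, entry by entry, by

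$$\begin{pmatrix}-E_m&(r-r^-)-1-E_m\\(r^+-r)-1-E_m&-E_m\end{pmatrix}.\tag{4.5}$$

For the terms left aside, (3.3) and Lemma 3.1 give the lower bound $-5\Lambda-2\ell-1$. This is at least $-\delta/3\ge-m/3$, because $\Lambda\le\ell+c'$ and $\delta\ge60(\ell+1)c'$.

Thus the coefficient of $x^{-m}$ in $\Psi$ always has valuation at least $-(m+2)/3$. Since $x^{-1}=-p/u$, the coefficient of $u^{-m}$ has valuation at least $2(m-1)/3$. So $\Psi$ is integral, $v_s(\Psi)\ge-s$, and the terms with $m\ge2$ vanish modulo $\mathfrak m_F$.

For $m=1$, the bound (4.5) and $r>r^-$ show that only the lower left entry can survive modulo $\mathfrak m_F$. That entry is

$$\frac{-d(d-c)}{(\delta-1)\delta}\cdot\frac{G_1}{G_2}\cdot\frac{-p}{u}=\frac{\psi}{\rho u}.$$

Since $\delta(\delta-1)$ is a unit, $v(\psi)=r^+$. Part (a) now follows, because $\Theta$ is the adjugate of $\Psi$ and has determinant $(1+p/u)^h$.

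(b) The matrix $\Psi^0$ is built from the polynomials $(c-z)/c$ and $z/c$, whose coefficients have valuation at least $-\ell$. Leave aside the terms of the first row with $m\ge c$, which occur only in case (st). The other coefficients are values of these two polynomials multiplied by

$$\frac{\gamma_m}{\gamma_0}=\frac{(-1)^m[b]_m[d]_m}{m!\,(c-1)\cdots(c-m)}\qquad\text{or}\qquad
\frac{\gamma_{c+m}}{\gamma_c}=\frac{[b-c]_m[d-c]_m}{m!\,(c+1)\cdots(c+m)}.$$

By Lemma 2.3 and (R2), those coefficients have valuation at least $-2\ell-m$. For the remaining terms, (3.3), Lemma 3.1, and (R3) give the bound $-5\Lambda-\ell\ge-6\ell-5c\ge-6\ell-5m$. ∎

**Proposition 4.2.** *There are $s_i\in[1/3,2/3]$, and bases of the $\mathcal M_i$ on $1/p<v(u)<\infty$, in which Frobenius has matrices $(1+X_i)B_i$ with $v_{s_i}(X_i)>0$.*

*Proof.* **Choice of $s$.** In case (cr) take $s=1/2$. In case (st), define $s$ by the equation $v_s(y_1)=2$. We must check that $s\in[1/3,2/3]$.

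Since $v(p/\mathcal L^*)=(t+1)/2$, formula (3.7) gives

$$v_s(y_1)=(s-\tfrac12)\delta+\tfrac12(t-\delta+1)+v(S_2/S_1).$$

By (1.1), (1.2), and Lemma 3.1, we have $|t-\delta|\le c'+5\Lambda+4\ell+2$. Also $S_2/S_1=\gamma_dG_2/(\gamma_bG_1)$, so $|v(S_2/S_1)|\le4\Lambda+2\ell+1$. Using (R3) and then (R1),

$$|s-\tfrac12|\,\delta\le7c'+\tfrac{21}2\ell+\tfrac92\le(\ell+1)(10c'+5)\le\delta/6,$$

as required. Furthermore, (3.7) and (4.2) give $v_s(y_2)=ks+\theta-2\ge0$.

**Removing $\mathsf L(y_2)$.** Write $y_2=\varphi(y_3)$ with $y_3\in Fu^{-c'}$. Multiply the basis of $\mathcal M_{i-1}$ on the right by $\Gamma'=C'^{-1}\mathsf L(-y_3)C'$, and do this for every $i$. The new matrix of Frobenius is

$$\Gamma^{-1}A\,\varphi(\Gamma')=\Gamma^{-1}\,\Theta\,\mathsf U(y_1)\,Y\,\Xi_1\,C',\qquad \Xi_1=\mathsf L(y_2)\,\Xi\,\mathsf L(-y_2).$$

Since $YC'=\mathsf U(\eta u^k)\operatorname{diag}(u^{n+k},u^n)T^0$, this equals

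$$\Gamma^{-1}\cdot\Theta\,\Big[\mathsf U(y_1)\cdot Y\Xi_1Y^{-1}\cdot\mathsf U(\eta u^k)\Big]\,\Theta^{-1}\cdot B.\tag{4.6}$$

**Estimates.** We have

$$v_{s'}(y_3)=v_s(y_2)+c'(ps-s')\ge(p-2)/3.$$

By (3.5), $v(C')+v(C'^{-1})\ge-|r'|-3\ell\ge-5\ell-1$. Hence $v_{s'}(\Gamma'-1)>0$. As this holds at every index, $v_s(\Gamma^{-1}-1)>0$.

Next we show that each of the three factors in brackets differs from $1$ by a matrix with $v_s\ge2$. For the first factor, this is the choice of $s$. For the third, $v_s(\eta u^k)\ge10(\ell+1)-4\ell-1$. For the second, Lemma 4.1(b) and $v_s(\varphi(x))=ps-1$ give $v_s(\Xi-1)\ge ps-6-6\ell$. The same bound holds for $\Xi_1$, because $v_s(y_2)\ge0$. Therefore

$$v_s(Y\Xi_1Y^{-1}-1)\ge(p-k)s-6-6\ell-|\theta|\ge10(\ell+1)-9\ell-7\ge3.$$

By Lemma 4.1(a), conjugation by $\Theta$ lowers $v_s$ by at most $2s<2$. So (4.6) has the required form. ∎

### 4.2. Descent

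**Proposition 4.3.** *The $\mathcal M_i\otimes\mathcal R$ have bases in which the matrices of Frobenius lie in $\mathrm{GL}_2(\mathcal R^{\rm int})$ and are congruent to the $B_i$ modulo $\mathfrak m_F$.*

*Proof.* Restrict the basis of $\mathcal M_i$ from Proposition 4.2 to the annulus $s_i\le v(u)\le ps_{i+1}$. We regard the $i$-th matrix of Frobenius as a function on the circle $v(u)=s_i$.

By Lemma 4.1(a), $B_i\in\mathrm{GL}_2(\mathcal R^{\rm int}_{s_i})$ and $v_{s_i}(B_i)+v_{s_i}(B_i^{-1})\ge-(k_i+2)s_i$. So if a matrix $Z$ involves only positive powers of $u$, then

$$v_{s_i}\big(B_i\varphi(Z)B_i^{-1}\big)\ge v_{s_{i-1}}(Z)+(p-k_i-2)s_i-s_{i-1}\ge v_{s_{i-1}}(Z)+1.\tag{4.7}$$

Choose $0<\epsilon\le1$ with $v_{s_i}(X_i)\ge\epsilon$ for all $i$. Write $X_i=X_i^++X_i^-$, where $X_i^+$ collects the positive powers of $u$. Let $e=\min_iv_{s_i}(X_i^+)$, so $e\ge\epsilon$.

The matrix $1+X_i^+$ is invertible on the disc $v(u)\ge s_i$, and we use it to change the basis of $\mathcal M_i$. The new matrix of Frobenius is $(1+\widetilde X_i)B_i$, where

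$$1+\widetilde X_i=(1+X_i^+)^{-1}(1+X_i)\big(1+B_i\varphi(X_{i-1}^+)B_i^{-1}\big).$$

By (4.7), $v_{s_i}(\widetilde X_i-X_i^-)\ge e+\epsilon$. So the bound $\epsilon$ is preserved, and $e$ increases by at least $\epsilon$.

Repeating this step, the changes of basis converge. In the limit, Frobenius has matrices $A_i=(1+X_i)B_i$, where $v_{s_i}(X_i)>0$ and $X_i$ involves no positive powers of $u$. The coefficients of $X_i$ then lie in $\mathfrak m_F$. Hence $A_i\in\mathrm{GL}_2(\mathcal R_{s_i}^{\rm int})$ and $\overline A_i=\overline B_i$.

Let $\mathbf e_i$ be the limiting basis. Then $\varphi(\mathbf e_{i-1})A_i^{-1}$ is a basis of $\mathcal M_i$ on $s_{i-1}/p\le v(u)\le s_i$. It agrees with $\mathbf e_i$ on the circle $v(u)=s_i$, so it extends $\mathbf e_i$. By iteration, $\mathbf e_i$ extends to a basis on $0<v(u)\le ps_{i+1}$, and Frobenius still has matrix $A_i$. ∎

### 4.3. Proofs of Theorem 1.1 and Corollary 1.3

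*Proof of Theorem 1.1.* By Propositions 2.1 and 4.3, we may compute $\overline V$ from the matrices

$$\overline B=\mathsf L\big(-\overline{\psi/\rho}\;u^{-1}\big)\operatorname{diag}(u^{n+k},u^n)\,\overline{T^0}\ \in\ u^n\mathrm{Mat}_2(\mathbb F[\![u]\!]).$$

The second row of $T^0$ is that of $T$. By (3.6) and (4.1), $T_{2j}$ is a unit exactly when $(-1)^jr'\le0$. In that case the leading term of $\overline B\varepsilon_j$ is $\overline T_{2j}u^n\varepsilon_2$.

Otherwise $j\ne j^*$, and $\overline{T^0}\varepsilon_j=\bar a\,\varepsilon_1$ with $a=(-1)^{j+1}\det T/T_{2j^*}$. The leading term of $\overline B\varepsilon_j$ is then

$$\bar a\,u^{n+k}\varepsilon_1\ \text{ if }r<r^+,\qquad -\bar a\,\overline{\psi/\rho}\;u^{n+k-1}\varepsilon_2\ \text{ if }r=r^+.$$

These are the maps $g_i$ and the exponents in the table of Section 1.1.

For the constants, put $\sigma_{i,1}=\zeta_i$ and $\sigma_{i,2}=\zeta_i\rho_i$. In each of the three cases, (3.6) shows that the unit just found is the constant in the table multiplied by $\sigma_{i-1,j}/\sigma_{i,g_i(j)}$. These factors cancel along the closed path $j_0,\dots,j_{f'}$. So $a_1\cdots a_{f'}$ is a unit, and Lemma 2.2 shows that $\chi$ occurs in the restriction of $\overline V$ to $G_{\mathbb Q_{p^{f'}}}$. This proves the theorem when $f'=f$.

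Suppose $f'=2f$. Then every $g_i$ is a bijection and $j_{i+f}\ne j_i$, so $\{m_i,m_{i+f}\}=\{n_i,n_i+k_i\}$. The exponent of $\omega_{2f}$ in $\chi$ is therefore congruent to $\sum_{i=1}^f\pm k_ip^{f-i}$ modulo $p^f+1$. Since $0<k_i<p$, this sum is non-zero and has absolute value less than $p^f$. So $\chi$ differs from its conjugate under $G_K$. It follows that $\overline V$ is irreducible and induced from $\chi$. ∎

*Proof of Corollary 1.3.* Write $|r_i|=-\epsilon_ir_i$ with $\epsilon_i=\pm1$. Substituting (1.1) into itself once around the cycle gives, for each index $i_0$,

$$\Big(1-\prod_i\epsilon_i\Big)r_{i_0}=\sum_i\pm v(\mu_i^2/\nu_i).$$

If some $r_{i_0}$ is an integer, the left side is even for that index. If no $r_i$ is an integer, then $g_i$ is the identity for $r_{i-1}<0$ and the transposition for $r_{i-1}>0$. Reducibility then forces $\prod\epsilon_i=1$, and the left side is zero.

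By (1.2), $v(\mu_i^2/\nu_i)-(h_i-t_i)$ is the integer

$$c_i-c_{i-1}-2b_i+2v(\kappa_i)+v(\Delta_i)-v(\Delta_{i-1}).$$

These integers have even sum, so any signed sum of them is even. Hence $\sum\pm(h_i-t_i)\in2\mathbb Z$. ∎

## 5. Existence of regular centers

### 5.1. Solving the cyclic system

Fix $c=(c_i)$. Suppose we are given non-empty intervals of integers $\mathfrak B_i$ such that $(b,c)$ is an $\ell$-regular center for every $b\in\prod\mathfrak B_i$.

For $b_i\in\mathfrak B_i$, put

$$\pi_i(b_i)=\delta_i+v(\kappa_i^2\Delta_i),\qquad J_i(b_i)=\big[\pi_i(b_i)-r_i^+,\ \pi_i(b_i)-r_i^-\big).$$

Define a function $Z_i$ on $J_i(b_i)$ by

$$Z_i(X)=v(\Delta_i)+|\pi_i(b_i)-X|.$$

**Lemma 5.1.** *As $b_i$ runs through $\mathfrak B_i$, the intervals $J_i(b_i)$ are adjacent, and $Z_i$ is continuous on their union. Suppose that, for all $i$, the function $t_i+c_{i-1}+Z_{i-1}$ takes its values in*

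$$I_i=[\pi_i(\max\mathfrak B_i),\ \pi_i(\min\mathfrak B_i)].$$

*Then (1.1) has a rational solution for some $b\in\prod\mathfrak B_i$.*

*Proof.* Drop the index $i$. Replacing $b$ by $b+1$ replaces $d$ by $d-1$ and $\delta$ by $\delta-2$. From the definitions,

$$\frac{\kappa(b+1)}{\kappa(b)}=\frac{\delta(\delta-1)}{d(c-b)},\qquad
\frac{\Delta(b+1)}{\Delta(b)}=-\frac{\delta-2}{\delta}\cdot\frac{d(c-b)}{(b+1)(d-c-1)}.\tag{5.1}$$

By (R1), the numbers $\delta$, $\delta-1$, and $\delta-2$ are units. So (5.1) gives

$$\pi(b)-r^+(b)=\pi(b+1)-r^-(b+1),$$

$$v(\Delta(b))+r^+(b)=v(\Delta(b+1))-r^-(b+1).$$

The first equality says that the intervals are adjacent. The second says that $Z$ is continuous.

Now put $X_i=\pi_i(b_i)-r_i$. By (1.2), the system (1.1) becomes

$$X_i\in J_i(b_i),\qquad X_i=t_i+c_{i-1}+Z_{i-1}(X_{i-1}).$$

By hypothesis, the right-hand side defines a continuous map $I_{i-1}\to I_i$. The composite $I_0\to I_0$ has a fixed point, which gives a real solution.

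Once $b$ and the signs of the $r_i$ are fixed, (1.1) consists of linear equations and inequalities with rational coefficients. So there is also a rational solution. ∎

We will use the inclusion $\Omega\subseteq[0,H]^f$, which one checks at the largest $t_i$. We will also use

$$2b_i=h_i+c_i-\delta_i,\qquad 2(c_i-b_i)=c_i+\delta_i-h_i,\qquad 2(d_i-c_i)=h_i+\delta_i-c_i.\tag{5.2}$$

If we substitute $pt_i/(p-1)$ for $\delta_i$ and $t_{i+1}/(p-1)$ for $c_i$, the inequalities defining a center become those defining $\Omega$.

### 5.2. Proof of Theorem 1.2(a)

Put $c_{i-1}=\lfloor t_i/(p-1)\rfloor$, and let $\mathfrak B_i$ be the set of $b_i$ with $|\delta_i-c_{i-1}-t_i|\le5\ell+3$.

The substitution just described changes each expression in (5.2) by less than $5(\ell+1)$. By our assumption on the inequalities defining $\Omega$, each $(b,c)$ is therefore a center.

Condition (R1) holds because $k_i$ is within $5\ell+3$ of $t_i-(p-1)c_{i-1}$. Next, $d_i\le2p^\ell+p<p^{\ell+1}$, so $\Lambda\le\ell$. This gives (R3) and the first part of (R2). The second part follows from $|c_i+j|<p^{\ell+1+|j|}$.

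By Lemma 3.1, $Z_i$ takes values in $[-2\ell,3\ell+1]$, and $\pi_i(b_i)-\delta_i\in[-2\ell,3\ell]$. As $b_i$ runs through $\mathfrak B_i$, the least value of $\delta_i-c_{i-1}-t_i$ is at most $-5\ell-1$, and the greatest is at least $5\ell+1$. So $I_i$ contains $t_i+c_{i-1}+[-2\ell,3\ell+1]$, and Lemma 5.1 applies. ∎

### 5.3. Proof of Theorem 1.2(b)

We may assume that $p$ and $H$ are large, and we take $\ell=2$. Constants in $O(\cdot)$ are absolute, while $o(\cdot)$ may depend on $p$ and $f$. We attach a box to most $c\in\mathbb Z^f$ and then show that these boxes are disjoint.

**Good points.** Call $c$ *interior* if the point $((p-1)c_{i-1})_i$ lies in $\Omega$, at distance at least $(\log H)^2$ from the boundary. Since $\Omega$ is convex, the number of interior points is

$$\mathcal N=(p-1)^{-f}\operatorname{vol}\Omega+o(H^f).$$

For interior $c$, let $\mathfrak B_i$ be the set of $b_i$ with $90\le k_i\le p-90$. When $H$ is large, every $b\in\prod\mathfrak B_i$ gives a center satisfying (R1) and (R3). The *base center* is the one with $b_i=\max\mathfrak B_i$, so that $k_i\in\{90,91\}$.

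Call an interior point *good* if each of the $5f$ numbers $y\in\{b_i,\,c_i,\,d_i,\,c_i-b_i,\,d_i-c_i\}$ of its base center satisfies

$$v(y+j)\le2+|j|/p\qquad\text{for all }j\ne-y.\tag{5.3}$$

If (5.3) fails, then $y$ is within $pe$ of a non-zero multiple of $p^e$, for some $e$ with $3\le e\le O(\log H)$. By (5.2), $2y$ differs by at most $1$ from an integral affine function of $c$ in which the coefficient of $c_i$ is prime to $p$. Counting along lines parallel to the $c_i$-axis, a given $y$ and $e$ exclude $O(ep^{1-e}\mathcal N+peH^{f-1})$ points. So the number of good points is

$$\big(1-O(f/p^2)\big)\mathcal N-o(H^f).\tag{5.4}$$

**The boxes.** Let $c$ be good. As $b_i$ runs through $\mathfrak B_i$, each of the numbers $y$ moves by less than $p$. So (R2) holds throughout, and each moving $y$ meets at most one multiple of $p$. By (5.1), $v(\kappa_i)$ and $v(\Delta_i)$ then vary by $O(1)$.

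Let $\xi_i(c)$ be the value of $v(\kappa_i^2\Delta_i/\Delta_{i-1})$ at the base center. It follows that there is an absolute constant $C_1$ such that Lemma 5.1 applies to every $t$ in the box

$$\prod_i\Big((p-1)c_{i-1}+\xi_i(c)+[C_1,\,p-C_1]\Big).\tag{5.5}$$

By Lemma 3.1, $\xi_i(c)=O(\log H)$, so this box lies in $\Omega$. Let $\Omega'$ be the union of the boxes (5.5) over good $c$.

**Disjointness.** Put $\beta(y)=v(y!)-y/(p-1)$. Up to sign, $\kappa_i$ and $\Delta_i/\delta_i$ are ratios of $O(1)$ factorials. The arguments in the numerator and in the denominator have the same sum, up to an error of at most $2$. Hence $\xi_i(c)$ is a signed sum of $O(1)$ values $\beta(y)$, plus $O(1)$.

One of the arguments is $\delta_i=pc_{i-1}+k_i$, and $\beta(\delta_i)=\beta(c_{i-1})+O(1)$. Every other argument is, up to sign and a shift by at most $1$, one of the numbers in (5.3).

Let $\tilde c$ be another good point, at distance $R\ge1$ from $c$ in the maximum norm. Corresponding arguments $y$ and $\tilde y$ differ by some $m\le pR$. By (5.3), the integers between them have valuation at most $R+3$. By Legendre's formula, $|\beta(m)|\le1+\log_p(pR)$. So Lemma 2.3 gives $\beta(\tilde y)-\beta(y)=O(R)$.

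Therefore $|\xi_i(\tilde c)-\xi_i(c)|\le C_2R$ for an absolute constant $C_2$. The corners of the two boxes then differ by at least $p-1-C_2$ in some coordinate. After enlarging $C_1$ so that $2C_1>C_2+1$, the boxes are disjoint.

Each box has volume $(p-2C_1)^f$. Together with (5.4), this gives

$$\operatorname{vol}\Omega'\ge\big(1-O(f/p)\big)\operatorname{vol}\Omega-o(H^f).$$

This completes the proof. ∎
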